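\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Ricci limits of $4$-manifolds are orbifolds]{Non-collapsed Ricci limits of $4$-manifolds with bounded topology are orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Gromov-Hausdorff limit of closed oriented $4$-manifolds with Ricci curvature and volume bounded below, and with diameter and second Betti number bounded above. We prove that:
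\begin{enumerate}[1)]
\item every point of $X$ has a neighborhood homeomorphic to its tangent cones,
\item $X$ is a topological orbifold, and the number of its singular points is bounded in terms of the four given bounds.
\end{enumerate}

This extends the topological part of the orbifold compactness theorem from two-sided to one-sided Ricci bounds. It proves the Cheeger-Colding codimension four conjecture for $4$-dimensional sequences of bounded topology. As an application, every singularity of a non-collapsed limit of $4$-tori or $4$-spheres is of type $\R^4/Q_8$. For tori this was known for K\"ahler metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Zh}, Zhou constructed metrics on $T^4$ with a lower Ricci bound and an upper diameter bound whose limit has a singular point of type $\R^4/Q_8$, where $Q_8$ is the quaternion group. Thus the stability of tori, proved by Bru\`e-Naber-Semola \cite{BNS} under a lower sectional curvature bound, fails for Ricci curvature. For non-collapsed K\"ahler metrics on $T^4$, Zhou also showed that nothing worse can happen: the limit is an orbifold with only such singularities. His proof uses the complex analytic structure of the limit, and leaves the following question open even for $T^4$.

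\begin{question}\label{question}
Let $X$ be a non-collapsed limit of metrics on a fixed closed $4$-manifold, with Ricci curvature bounded below and diameter bounded above. Is $X$ a topological orbifold?
\end{question}

Under a two-sided Ricci bound the answer is yes, by Anderson \cite{An1}, Bando-Kasue-Nakajima \cite{BKN} and Tian \cite{Ti}; see also Cheeger-Naber \cite{CN}. Under a lower bound, Cheeger-Colding \cite[Conjecture 0.7]{CC2} conjectured that a non-collapsed limit is a topological manifold outside a set of codimension four. In dimension four, Bru\`e-Pigati-Semola \cite{BPS} proved the infinitesimal statement. All tangent cones at a point $x$ are homeomorphic to one cone $\R^4/\Gamma_x$, where $\Gamma_x\leq SO(4)$ is finite and acts freely on $\Sph^3$, and
$$\Sigma(X)=\{x\in X:\Gamma_x\neq 1\}$$
has Hausdorff dimension zero. Their theorem does not say that $\Sigma(X)$ is discrete, or that the tangent cones describe a neighborhood of $x$.

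Our main theorem answers Question \ref{question} affirmatively for oriented manifolds. It only needs a bound on $b_2$.

\begin{thm}\label{main}
For $D,v,b>0$ there is a constant $N_0(D,v,b)$ with the following property. Let $(M_i^4,g_i)\xrightarrow{GH}(X,d)$ be closed oriented manifolds with
\begin{equation}\label{class}
\Ric_{g_i}\geq -3,\qquad \diam(M_i)\leq D,\qquad \Vol(M_i)\geq v,\qquad b_2(M_i)\leq b .
\end{equation}
\begin{enumerate}[1)]
\item Every $x\in X$ has a neighborhood homeomorphic to $\R^4/\Gamma_x$.
\item The set $\Sigma(X)$ has at most $N_0$ points.
\item After passing to a subsequence, there is a finite set $F\subset X$ such that every open set $U\Subset X\setminus F$ admits open embeddings into $M_i$, for large $i$, which converge to the inclusion.
\end{enumerate}
\end{thm}

\begin{rmk}
The bound on $b_2$ cannot be dropped. Menguy \cite{Me} constructed $4$-dimensional non-collapsed limits which are not manifolds although all their tangent cones are homeomorphic to $\R^4$. Our conclusions are topological, and we make no claim about smooth structures.
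\end{rmk}

For tori, we can remove the K\"ahler assumption from Zhou's result. His example shows that the remaining singularity does occur.

\begin{prop}\label{tori}
In Theorem \ref{main}, assume that the $M_i$ are all homeomorphic to $T^4$, or all homeomorphic to $\Sph^4$. Then every singular point of $X$ has a neighborhood homeomorphic to $\R^4/Q_8$. If there is no singular point, then $X$ is homeomorphic to $M_i$.
\end{prop}

Let us outline the proof of Theorem \ref{main}. With a two-sided Ricci bound, one counts singular points by the $L^2$ norm of the curvature. We have no such estimate. Nor can we count them by $b_2$, because Zhou's singularity arises from collapsing an $\R P^2$, which carries no rational homology. Instead we prove an $\epsilon$-regularity statement: a ball which has zero intersection form and is close to a cone over a topological $3$-sphere has no singularity at its center.

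If $\Gamma_x$ is not perfect, the complement of the singularity carries a nontrivial flat line bundle. A harmonic section of it violates the Bochner inequality. There remains the binary icosahedral group $I^*$. The Poincar\'e sphere $P=\Sph^3/I^*$ embeds locally flatly in $\R^4$, so no purely topological argument excludes it. The key step is the following.

\begin{prop}\label{poincareintro}
Let $(M_i^4,g_i,p_i)$ be complete, oriented and non-collapsed, with $\Ric_{g_i}\geq-\delta_i\to0$. Suppose that they converge to a metric cone whose cross-section is homeomorphic to $P$. Then for some $R$, the ball $B_R(p_i)$ has nonzero intersection form for infinitely many $i$.
\end{prop}

The closest earlier result is due to An-Yoon \cite{AY}: a contractible $4$-manifold with $\Ric\geq0$ and Euclidean volume growth is homeomorphic to $\R^4$. From their work we take the idea of finding a hypersurface of positive scalar curvature whose exterior has controlled fundamental group. They use global $3$-convex exhaustions and the Gerstenhaber-Rothaus theorem. We work in a bounded annulus, with an outermost hypersurface of prescribed mean curvature and a covering argument from topological censorship \cite{EGP}. We conclude with an instanton obstruction, in the spirit of Chodosh-M\'aximo-Mukherjee \cite{CMM}.

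Outside a finite set, $X$ is then a homology manifold, and it has a cell-like resolution. The disjoint disks criterion is not available in dimension four. We follow the scheme of Edwards' proof \cite{Ed}, and obtain the necessary general position from cone charts at many scales. The Baire category argument which produces these charts is borrowed from \cite{BPS}.

This paper is organized in the order of this outline. Section \ref{seclocal} studies the local connectivity of the $M_i$. Proposition \ref{poincareintro} is proved in Section \ref{secpoincare}, and $\Sigma(X)$ is bounded in Section \ref{secfinite}. Section \ref{secshrink} contains the shrinking argument. Theorem \ref{main} and Proposition \ref{tori} are proved in Section \ref{secproof}.

\section{Local connectivity of the approximating manifolds}\label{seclocal}

\subsection{Cones and controlled equivalences}

All Riemannian $4$-manifolds below are oriented. Convergent sequences are realized in a common metric space.

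A \emph{cone sequence} is a sequence of complete manifolds $(M_i^4,g_i,p_i)$, with $\Ric_{g_i}\geq-\delta_i\to0$ and $\inf_i\Vol(B_1(p_i))>0$, which converges to a metric cone $(C,o)$. For such a sequence we write $B_r=B_r(p_i)$ and $A(r,s)=B_s\setminus\bar B_r$. We decompose $C=\R^k\times C(Z')$ with $k$ maximal. Its points are denoted by $(t,w)$, and $|w|$ is the distance to the \emph{spine} $\R^k\times\{o\}$. The spine is the set of all vertices of $C$. Tangent cones at points off the spine split $\R^{k+1}$.

\begin{thm}[{\cite{CC2}, \cite[Theorems 1.1, 1.6, 1.11]{BPS}}]\label{bps}
Let $C$ be the limit of a cone sequence. Then $k\neq3$, and the cross-section of $C$ is homeomorphic to a space form $\Sph^3/\Gamma$. If $k=1,2$, then $Z'$ is homeomorphic to $\Sph^{3-k}$. Along a non-collapsed convergent sequence of such cones, the cross-sections are eventually homeomorphic to that of the limit.
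\end{thm}

We call $C$ \emph{spherical} if $\Gamma=1$. This holds whenever $k\geq1$.

An open subset of a $4$-manifold is \emph{neutral} if the intersection pairing on its second integral homology vanishes identically. Disjoint non-neutral open sets contain linearly independent classes. Therefore
\begin{equation}\label{pigeon}
\text{among any $b_2(M)+1$ disjoint open subsets of $M$, one is neutral.}
\end{equation}
A sequence $M_i\to Y$ is \emph{neutral at $y\in Y$} if, for some $r>0$, the set $B_r(y)\cap M_i$ is neutral for all large $i$. A cone sequence is \emph{neutral} if, for every $R$, the ball $B_R$ is neutral for all large $i$.

We say that $M_i\to Y$ is \emph{$LC^q$ at $y$} if for every $\epsilon>0$ there is $r>0$ such that, for all large $i$, every map $\Sph^j\to B_r(y)\cap M_i$ with $j\leq q$ is null-homotopic in $B_\epsilon(y)\cap M_i$. We write $LC^\infty$ if this holds for every $q$.

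Let $\Psi:N\to Y$ be proper over a neighborhood of a compact set $K$. It is an \emph{$\epsilon$-equivalence over $K$} if it has a homotopy inverse over $K$ such that the tracks of both homotopies have diameter less than $\epsilon$, measured in $Y$.

If a sequence is $LC^q$ at every point of an open set, then it has a common local $q$-connectivity function near each compact subset. The usual skeleton-by-skeleton constructions give the following.

\begin{fact}[\cite{Pe,GPW}]\label{lgc}
Let $M_i^4\to Y$, and let $U\subset Y$ be open and finite dimensional.
\begin{enumerate}[1)]
\item Suppose that the sequence is $LC^1$ at every point of $U$, and let $K\subset U$ be compact. If a loop in $M_i$ is $o(1)$-close to a loop which contracts in $K$, then it contracts in an $o(1)$-neighborhood of $K$. This holds uniformly in the loop.
\item Suppose that the sequence is $LC^\infty$ at every point of $U$. Then $U$ is an ANR homology $4$-manifold, and the Gromov-Hausdorff approximations can be chosen to be $o(1)$-equivalences over each compact subset of $U$.
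\end{enumerate}
\end{fact}

We also need the $\alpha$-approximation theorem in its local form.

\begin{thm}[\cite{CF,FW}]\label{alpha}
Let $U$ be a topological $4$-manifold with a metric. Let $\Psi_i:N_i\to U$ be maps from $4$-manifolds which are $o(1)$-equivalences over each compact subset. Then for every open $U'\Subset U$ and large $i$, there are open embeddings $e_i:U'\to N_i$ such that $\Psi_i e_i$ converges uniformly to the inclusion. For compact $K\subset U'$, the image of $e_i$ eventually contains $\Psi_i^{-1}(K)$.
\end{thm}

This theorem is usually quoted globally, but its proof is local. In dimension five it is an induction over finitely many handles \cite{CF}. Dimension four follows as in \cite{FW}, by crossing with a circle and applying Quinn's controlled $h$-cobordism theorem over a compact set \cite{Q1}.

\subsection{Local contractibility}

The first lemma reduces the problem to vertices of cones.

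\begin{lmm}\label{blowup}
Let $M_i^4\to Y$ be non-collapsed with $\Ric\geq-3$, and let $C$ be a tangent cone at $y$. If the sequence is not $LC^q$ at $y$, then rescalings of a subsequence form a cone sequence with limit $C$ which is not $LC^q$ at $o$. This cone sequence is neutral if $M_i$ is neutral at $y$.
\end{lmm}

\begin{proof}
Let $\epsilon$ be a radius for which the definition fails, and let $s_j\to0$ be scales which realize $C$. There are arbitrarily large $i_j$ such that $B_{s_j/j}(y)\cap M_{i_j}$ contains a sphere of dimension at most $q$ which is essential in $B_\epsilon(y)\cap M_{i_j}$. Take $(M_{i_j},s_j^{-2}g_{i_j})$, with $i_j$ growing fast enough.
\end{proof}

\begin{lmm}\label{pi1}
Consider a cone sequence with limit $C$.
\begin{enumerate}[1)]
\item It is $LC^1$ at every point off the spine.
\item If $k\leq2$, there is $\epsilon>0$ such that, for large $i$, the image of $\pi_1(B_3)\to\pi_1(B_{100})$ is generated by loops in $B_{15}$ which stay at distance at least $\epsilon$ from the spine.
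\item If $C$ is spherical, this image is trivial for large $i$. In particular the sequence is $LC^1$ at $o$.
\end{enumerate}
\end{lmm}

\begin{proof}
We use downward induction on $k$. If $C=\R^4$, then $B_3$ is contractible in $B_4$ by the Reifenberg theorem of \cite{CC2}. Let $k\leq2$. Then 1) follows from Lemma \ref{blowup} and the induction hypothesis.

For 2), choose base points $q_i$ converging to a point with $t=0$ and $|w|=1$. Let $\tilde B$ be the universal cover of $B_{100}$, with a lift $\tilde q$ of $q_i$. The group in question is generated by deck transformations $\gamma$ with $d(\tilde q,\gamma\tilde q)\leq9$. By volume comparison on a fundamental domain, as in \cite{An2}, the number of deck transformations which move $\tilde q$ by at most $50$ is bounded independently of $i$.

Since $k\leq2$, the $2\epsilon$-neighborhood of the spine in $B_{30}$ has volume at most $c\epsilon^2$ for large $i$. Hence its preimage in $B_{25}(\tilde q)$ has volume at most $c'\epsilon^2$. A geodesic from $B_{1/2}(\tilde q)$ to $B_{1/2}(\gamma\tilde q)$ whose projection comes $\epsilon$-close to the spine spends time at least $\epsilon$ in this preimage. By the segment inequality \cite{CC1}, the endpoints of such minimizing geodesics form a set of measure at most $c''\epsilon$. Both balls have volume bounded below. So for small $\epsilon$, independent of $i$, some minimizing geodesic between them avoids the $\epsilon$-neighborhood. This proves 2).

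The complement of the spine in $B_{20}(o)$ is homotopy equivalent to $Z'$. If $C$ is spherical and $k\leq1$, then 3) follows from 1), 2) and Fact \ref{lgc}.

If $k=2$, the same argument shows that the image is cyclic, generated by a loop $\mu_i$ close to the circle $\{t=0,|w|=1\}$. It suffices to prove that $\mu_i$ vanishes in $H_1(B_3)$. Identify $C$ with $\R^2\times\R^2$, and choose smooth Gromov-Hausdorff approximations $\Psi_i:B_4\to C$. For generic $(t_0,c_0)$ near $(0,1)$, the preimage of the disk $\{t=t_0,|w|\leq c_0\}$ is a compact oriented surface in $B_3$. The cone is flat off the spine, so the sequence is $LC^\infty$ there. By Theorem \ref{alpha}, the boundary of the surface lies in the image of an embedding $e_i$ of a neighborhood of the circle, with $\Psi_ie_i$ close to the identity. Hence this boundary is homologous to $\pm\mu_i$.
\end{proof}

\begin{lmm}\label{homology}
For a neutral cone sequence with spherical limit, the maps $H_j(B_1;\Z)\to H_j(B_6;\Z)$, $j=2,3$, vanish for large $i$. The sequence is $LC^\infty$ at $o$.
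\end{lmm}

\begin{proof}
By Lemma \ref{pi1}, applied with each vertex as base point, the sequence is $LC^1$ everywhere. The cross-section is $\Sph^3$. So for large $i$, the annulus $A(3,4)$ lies in one component of $A(2,5)$, and all its loops contract there.

Let $z\in H_j(B_1;\Z)$ and $\xi\in H^j(B_6;\Q/\Z)$. We must show that $\xi(z)=0$. Represent the Poincar\'e dual of $\xi$ by a locally finite $(4-j)$-cycle, and cut it off in $A(3,4)$. The boundary of the inner part is a $1$-cycle, or a $0$-cycle with total coefficient zero. It therefore bounds in $A(2,5)$. Capping it off gives $z'\in H_{4-j}(B_5;\Q/\Z)$ with $z\cdot z'=\pm\xi(z)$.

By Lemma \ref{pi1}, the map $H_1(B_6;\Z)\to H_1(B_{200};\Z)$ vanishes. If $j=3$, then $z'$ is zero in $B_{200}$. If $j=2$, then its Bockstein is zero in $B_{200}$, so $z'$ comes from $H_2(B_{200};\Z)\otimes\Q/\Z$, and neutrality applies. In both cases $z\cdot z'=0$.

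These statements are invariant under scaling, and the balls have no homology in degrees at least $4$. So we have arbitrarily long chains of concentric balls in which each inclusion is trivial on $\pi_1$ and on reduced homology. By the eventual Hurewicz theorem \cite{Fe}, the composition of a chain whose length depends only on $q$ is trivial on $\pi_j$ for all $j\leq q$.
\end{proof}

Lemmas \ref{blowup} and \ref{homology} give the main result of this section.

\begin{prop}\label{lc}
Let $M_i^4\to Y$ be non-collapsed with $\Ric\geq-3$. If the sequence is neutral at $y$ and $\Gamma_y=1$, then it is $LC^\infty$ at $y$.
\end{prop}

In particular, every neutral cone sequence is $LC^\infty$ on $C\setminus\{o\}$. Let $Z$ be the cross-section of $C$. For any $0<r<R$, Theorem \ref{alpha} gives open topological embeddings
\begin{equation}\label{neck}
\phi_i:Z\times(r,R)\to M_i
\end{equation}
which converge to the inclusion in $C$. We call the image the \emph{neck}. We write $Z_t=\phi_i(Z\times\{t\})$, and $W_t$ for the compact region which contains $p_i$ and is bounded by $Z_t$.

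\section{The Poincar\'e sphere requires second homology}\label{secpoincare}

The hypersurfaces $Z_t$ are only topological. In this section we construct smooth substitutes. Fix a smooth function $\rho$ on $M_i$ with $|\rho-d(p_i,\cdot)|\leq o(1)$ and $|\nabla\rho|\leq1.01$. The mean curvature $H$ of a domain refers to its outward normal, and is positive for Euclidean balls.

We will minimize $\Per(G)-\int_Gh$, for smooth $h$, subject to obstacles. Away from the obstacles, the boundary of a minimizer is smooth and has $H=h$. We recall the maximum principle for such problems. Where $G$ is free to grow, no smooth domain with $H<h$ touches it from inside, and one with $H=h$ which touches it from inside coincides with it locally. Where $G$ is free to shrink, no smooth domain with $H>h$ touches it from outside.

\begin{lmm}\label{barrier}
For any cone sequence and large $i$, there is a compact smooth domain $\Omega_0$ with $B_{0.99}\subset\Omega_0\subset B_{1.01}$ and $H\geq2.9$.
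\end{lmm}

\begin{proof}
Let $G_i$ minimize $\Per(G)-\int_{G\setminus B_{1/2}}3\rho^{-2}$ among sets with $B_{1/2}\subset G\subset B_2$. On the cone, with $r=d(o,\cdot)$, integration along rays gives $\Per(G)\geq\int_G3r^{-1}$, with equality for balls about $o$. The function $3r^{-1}-3r^{-2}$ changes sign at $r=1$. Hence $B_1(o)$ is the unique minimizer of the limit problem.

By the coarea formula and volume convergence, there are radii $t_i\to1$ with $\limsup\Per(B_{t_i})\leq\Per(B_1(o))$. Compactness and lower semicontinuity of the perimeter under measured Gromov-Hausdorff convergence \cite{ABS} now show that $G_i\to B_1(o)$ in $L^1$.

The balls $B_3$ satisfy a uniform isoperimetric inequality, so the usual density estimates for minimizers hold uniformly. We apply them to $G_i$ outside $B_1$, where it is free to shrink, and to its complement inside $B_1$, where $G_i$ is free to grow. It follows that $d(p_i,\cdot)\to1$ uniformly on $\partial G_i$. Thus $\partial G_i$ is smooth and $H=3\rho^{-2}\to3$.
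\end{proof}

\begin{lmm}\label{censor}
For a neutral cone sequence and large $i$, there is a compact smooth domain $\Omega$ with $B_{0.09}\subset\Omega\subset B_{0.9}$ such that:
\begin{enumerate}[1)]
\item every component of $\partial\Omega$ admits a metric of positive scalar curvature,
\item $E=W_2\setminus\operatorname{int}\Omega$ is connected, and $\pi_1(Z_2)\to\pi_1(E)$ is an isomorphism.
\end{enumerate}
\end{lmm}

\begin{proof}
Choose a regular value $r_1\in(0.099,0.101)$ of $\rho$, and put $h=2/(\rho-r_1)$ on $\{\rho>r_1\}$. For small $\eta>0$, the domain $\Omega_1=\{\rho\leq r_1+\eta\}$ has $H<h$. The domain $\Omega_0$ has $H>h$.

We apply the theorem of Andersson-Metzger and Eichmair on the trapped region \cite{AM,Ei} to the tensor $-\frac h3g_i$. It says that among the compact smooth domains between $\Omega_1$ and $\Omega_0$ with $H\leq h$, there is one, $\Omega$, which contains all the others. Its boundary $Y$ is disjoint from both barriers, has $H=h$, and is stable.

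\smallskip
{\em Part 1. Scalar curvature.} Stability, the Gauss equation and the inequality $|II|^2\geq h^2/3$ give, as in the argument of Schoen-Yau,
$$\int_Y|\nabla u|^2+\tfrac12R_Yu^2\geq\int_Y\left(\tfrac12R_{g_i}+\tfrac23h^2-|\nabla h|\right)u^2 ,\qquad u\in C^\infty(Y).$$
Here $\frac23h^2-|\nabla h|\geq(\frac83-2.02)(\rho-r_1)^{-2}>0.6$ and $R_{g_i}\geq-4\delta_i$. So the conformal Laplacian of $Y$ is positive, which proves 1).

\smallskip
{\em Part 2. Position of $\Omega$.} Let $x\in Y$ be a point closest to $\partial\Omega_0$. The second variation of a shortest geodesic gives $h(x)=H(x)\geq2.9-2\delta_i\geq2.8$. Hence $x\in B_{0.82}$, and $\dist(\Omega,\partial\Omega_0)\geq0.17$. Since the limit is a cone, every point of $\Omega_0\setminus B_{0.9}$ is within $0.12$ of $\partial\Omega_0$. Thus $\Omega\subset B_{0.9}$.

\smallskip
{\em Part 3. Immersed hypersurfaces.} Let $E_0=\Omega_0\setminus\operatorname{int}\Omega$. We claim that its interior contains no closed immersed hypersurface $T$ with $|H|<h$.

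Otherwise let $T_\tau$ be its closed $\tau$-neighborhood, with $\tau$ small. At each boundary point, $T_\tau$ is touched from inside by a smooth local domain with $H<h$, bounded by a parallel sheet of $T$. Minimize $\Per(G)-\int_{G\setminus\Omega_1}h$ among sets with $\Omega_1\cup T_\tau\subset G\subset\Omega_0$. By the maximum principle, $\partial G$ avoids all the obstacles. So $G$ is a smooth domain with $H=h$ which contains $T$. This contradicts the maximality of $\Omega$.

\smallskip
{\em Part 4. The fundamental group.} Every component of $E_0$ meets $\partial\Omega_0$, since otherwise we could add it to $\Omega$. Let $Y_0$ be a component of $\partial\Omega_0$. Let $\hat E$ be the cover of the adjacent component of $E_0$ which corresponds to the image of $\pi_1(Y_0)$. Then $Y_0$ has a compact lift $\hat Y_0$. We claim that $\hat Y_0$ is the entire preimage of $\partial\Omega_0$.

Suppose not. Choose a smooth $h'$ on $E_0$ with $h'=h$ on $Y$ and $h/2\leq h'<h$ elsewhere. Attach an outer collar to $\hat Y_0$, and minimize
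$$\Per(G)+\int_{G\cap\hat E}h'$$
among sets $G$ containing this collar. The perimeter includes the part of $\partial G$ on the other boundary components of $\hat E$. The functional is positive, so a minimizer exists by local compactness and lower semicontinuity. It has finite volume, and $\hat E$ covers a compact manifold, so it is bounded by the density estimates.

Apply the maximum principle to the complement of $G$. It shows that $G$ contains a neighborhood of $\hat Y_0$, and that its closure avoids the other lifts of $\partial\Omega_0$. It also shows that a component of $\partial G$ which touches a lift of $Y$ is a boundary component of $\hat E$. Since $\hat E$ is connected, some component of $\partial G$ lies in its interior. This component is closed and smooth, with $|H|=h'<h$. Its projection contradicts Part 3.

The claim means that every path in $E_0$ with endpoints on $\partial\Omega_0$ can be deformed into $\partial\Omega_0$, relative to its endpoints. By Part 2, the collar $\phi_i(Z\times[0.95,2])$ lies in $E$. It contains $W_2\setminus\operatorname{int}\Omega_0$. Hence $E$ is connected and $\pi_1(Z_2)\to\pi_1(E)$ is onto. It is injective because $E$ lies in the neck.
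\end{proof}

We use the following result from instanton theory. It extends Taubes' theorem \cite{Ta} that there is no simply connected smooth homology cobordism from $P$ to itself.

\begin{thm}[Daemi \cite{Dae}]\label{daemi}
Let $V$ be a smooth integral homology cobordism between $P$ and an integral homology sphere. Then $\pi_1(P)\to\pi_1(V)$ is nontrivial.
\end{thm}

Now we prove Proposition \ref{poincareintro}, which we restate in the present terminology.

\begin{prop}[=Proposition \ref{poincareintro}]\label{poincare}
The cross-section of the limit of a neutral cone sequence is not homeomorphic to $P$.
\end{prop}

\begin{proof}
Suppose that $Z\cong P$. Take a sufficiently long neck and a large $i$. By Lemma \ref{pi1}, the image of $H_1(W_2)\to H_1(W_{500})$ is generated by loops in the neck, so it is zero. This inclusion is a homotopy equivalence, so $H_1(W_{500})=0$. The intersection form of $W_{500}$ is both unimodular and zero. Hence $W_{500}$ is acyclic, and its double $\mathcal S$ is a topological homology $4$-sphere. For a compact domain $V\subset\mathcal S$ with bicollared boundary, the Mayer-Vietoris sequence and Alexander duality give
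\begin{equation}\label{alex}
H_1(\partial V)\cong H_1(V)\oplus H^2(V).
\end{equation}

Let $\Omega$ and $E$ be as in Lemma \ref{censor}. Since $H_1(E)=0$, the group $H_1(\partial\Omega)$ is torsion free by \eqref{alex}. By Perelman's classification \cite{Per}, each component of $\partial\Omega$ is a connected sum of spherical space forms and copies of $\Sph^1\times\Sph^2$. So all the nontrivial space forms are copies of $\pm P$. Let $m$ be their total number.

The domain $\Omega\subset W_{500}$ is spin and has signature zero. Close it up with boundary sums of $E_8$-plumbings and copies of $\Sph^1\times D^3$. By Rokhlin's theorem, $m$ is even.

The projection of the neck restricts to a map $\partial\Omega\to P$ of degree $\pm1$. Hence $\partial\Omega$ represents a generator of $H_3(I^*;\Z)=\Z/120$. This class is the sum of the classes of the prime summands, and the copies of $\Sph^1\times\Sph^2$ contribute zero. An endomorphism of $I^*$ is trivial or bijective, because $I^*$ does not contain $A_5$. Accordingly, a summand $\pm P$ contributes zero or a generator. Reducing modulo $2$, we see that an odd number of summands contribute generators. As $m$ is even, some summand $Q=\pm P$ induces the trivial homomorphism. By Lemma \ref{censor}, the map $\pi_1(Q)\to\pi_1(E)$ is trivial.

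Now apply Lemma \ref{censor} at scale $100$. We obtain a domain $\Omega'$ with $B_9\subset\Omega'\subset B_{90}$, whose boundary components are again sums of copies of $\pm P$ and $\Sph^1\times\Sph^2$. Let $V$ be the component of $\Omega'\setminus\operatorname{int}\Omega$ containing $E$. It is smooth and neutral, and $H_1(V)$ is torsion free by \eqref{alex}.

Attach $3$-handles to $V$ so that its boundary becomes a disjoint union of copies of $\pm P$ and $\Sph^3$, one of which is $Q$. This does not change $\pi_1$, and it adds no classes to $H_2$. The intersection form is now rationally nondegenerate and zero, so $b_2=0$. Surgery on circles representing a basis of $H_1$ gives a manifold with $H_1=H_2=0$. Finally, remove neighborhoods of arcs so as to join all boundary components other than $Q$. We obtain a smooth homology cobordism from $Q$ to a homology sphere in which $\pi_1(Q)$ has trivial image. This contradicts Theorem \ref{daemi}.
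\end{proof}

\section{The singular points are finite in number}\label{secfinite}

We begin with the $\epsilon$-regularity statement.

\begin{lmm}\label{epsreg}
Consider a neutral cone sequence with spherical limit. Suppose that $\epsilon_i\to0$ and that $(M_i,\epsilon_i^{-2}g_i,p_i)$ converges to a cone $(C(Z),o)$. Then this cone is spherical.
\end{lmm}

\begin{proof}
Suppose that $Z\cong\Sph^3/\Gamma$ with $\Gamma\neq1$. The rescaled sequence is a neutral cone sequence. So $Z\not\cong P$ by Proposition \ref{poincare}, and therefore $H_1(Z)\neq0$.

Fix large constants $\Lambda$ and $L$, and then take $i$ large. We write $\epsilon=\epsilon_i$ and $r=d(p_i,\cdot)$. The constants $c$ below do not depend on $\Lambda$, $L$ or $i$. Let $Z_1$ and $W_1$ be given by \eqref{neck} for the rescaled sequence, so that $Z_1$ lies near $\{r=\epsilon\}$. Put $V=B_L\setminus\operatorname{int}W_1$.

\smallskip
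{\em Part 1. A flat line bundle.} The map $H_1(Z_1)\to H_1(W_1)$ has a nonzero element $a$ in its kernel. Otherwise all classes in $H^1(Z_1;\Q/\Z)$ would extend over $W_1$, and the nondegenerate linking form of $Z_1$ would vanish.

If $a$ also vanished in $H_1(V)$, it would be the Mayer-Vietoris boundary of a class in $H_2(B_L)$. That class vanishes in $B_{6L}$ by Lemma \ref{homology}, which forces $a=0$. So $a\neq0$ in $H_1(V)$, and there is a flat Hermitian line bundle on $V$ with nontrivial holonomy on $Z_1$.

By Lemma \ref{pi1} and Fact \ref{lgc}, loops in $A(\frac12,\frac34L)$ contract in $A(\frac14,L)$. Hence the bundle has a parallel unit section $\sigma$ over $A(\frac12,\frac34L)$.

\smallskip
{\em Part 2. A harmonic section.} Choose a smooth domain $G$ with $A(3\epsilon,\frac12L)\subset G\subset A(2\epsilon,\frac23L)$. Let $u$ be the harmonic section on $G$ which equals $0$ on the inner boundary and $\sigma$ on the outer boundary. Then $|u|\leq1$. The Cheng-Yau gradient estimate, applied on the universal cover of $G$, gives $|\nabla u|\leq c/r$ for $6\epsilon\leq r\leq L/4$. The Bochner formula gives $(\Delta+\delta_i)|\nabla u|\geq0$.

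Let $\mathcal G_x$ be the positive Dirichlet Green function of $-\Delta-\delta_i$ on $B_{4L}$, with pole $x\in B_L$. Since $\delta_iL^2\to0$ and the sequence is non-collapsed, the heat kernel estimates \cite{LY} give
$$c^{-1}d(x,\cdot)^{-2}\leq\mathcal G_x\leq c\,d(x,\cdot)^{-2}\quad\text{on }B_L .$$
Choose $x$ with $r(x)=L/2$. On the boundary of $A(6\epsilon,L/4)$ we have $|\nabla u|\leq c\epsilon\mathcal G_{p_i}+cL\mathcal G_x$. The maximum principle then yields
\begin{equation}\label{grad}
|\nabla u|\leq c\left(\epsilon r^{-2}+L^{-1}\right)\qquad\text{for }6\epsilon\leq r\leq L/4 .
\end{equation}
Comparing the subharmonic function $|u-\sigma|$ with $\mathcal G_{p_i}$ on $G\cap\{r\geq1\}$, we also get $|u-\sigma|\leq cr^{-2}$. So $|u(q)|\geq\frac12$ at a point $q$ with $1\leq r(q)\leq c$.

Let $q'$ be the point with $r(q')=\Lambda\epsilon$ on a minimizing geodesic from $p_i$ to $q$. By \eqref{grad},
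$$|u(q')|\geq\tfrac12-c(\Lambda^{-1}+L^{-1}).$$
Since $\diam Z\leq\pi$, the group $\pi_1(Z)$ is generated by loops of length at most $7$ at any base point. So there is a loop at $q'$ in $A(\Lambda\epsilon/2,2\Lambda\epsilon)$, of length at most $8\Lambda\epsilon$, whose holonomy is a $|\Gamma|$-th root of unity $\zeta\neq1$. Integrating \eqref{grad} around it gives
$$|\zeta-1|\,|u(q')|\leq c(\Lambda^{-1}+L^{-1}).$$
The last two inequalities are incompatible when $\Lambda$ and $L$ are large.
\end{proof}

\begin{prop}\label{finite}
If $X$ is a limit of closed oriented manifolds satisfying \eqref{class}, then $\#\Sigma(X)\leq N_0(D,v,b)$.
\end{prop}

\begin{proof}
We may take $b$ to be an integer. Suppose that there are such limits $X_j$ with $\#\Sigma(X_j)\geq j$. They are uniformly doubling, so every finite subset has a fixed fraction of its points in a subset whose diameter is $100$ times smaller. Iterating this, we find $x_j\in X_j$ such that the number of dyadic annuli about $x_j$ which meet $\Sigma(X_j)$ tends to infinity.

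The Bishop-Gromov volume ratio at $x_j$ is monotone in the radius, and lies between two positive constants. Take $L_j\to\infty$ slowly. By the pigeonhole principle, there are $b+1$ points of $\Sigma(X_j)$, at distances $r_{j,0},\dots,r_{j,b}$ from $x_j$, with the following properties. The intervals $[r_{j,l}/L_j,L_jr_{j,l}]$ are disjoint and contained in $(0,1)$, and the volume ratio varies by $o(1)$ on each of them.

For each of these points, choose a scale less than $r_{j,l}/j$ at which $X_j$ is $1/j$-close to a tangent cone there. Choose a manifold $M_j$ satisfying \eqref{class} whose distance to $X_j$ is less than $1/j$ times all these scales. By \eqref{pigeon}, one of the annuli of radii $r_{j,l}/2$ and $2r_{j,l}$ is neutral in $M_j$. Let $y_j\in M_j$ approximate the corresponding point of $\Sigma(X_j)$, and rescale $M_j$ by $r_{j,l}^{-1}$.

By \cite{CC1}, a subsequence converges to a metric cone, and $y_j$ converges to a point $y$ at distance $1$ from the vertex. The sequence is neutral at $y$, and the tangent cones at $y$ split a line. So for $s_j\to0$ slowly enough, a subsequence of $(M_j,s_j^{-2}g_j,y_j)$ is a neutral cone sequence with spherical limit. By the choice of scales and Theorem \ref{bps}, a further blow-up at $y_j$ subconverges to a non-spherical cone. This contradicts Lemma \ref{epsreg}.
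\end{proof}

\section{Shrinking a resolution}\label{secshrink}

In this section we prove the following.

\begin{prop}\label{manifold}
Let $M_i\to X$ be as in Theorem \ref{main}. Let $U\subset X\setminus\Sigma(X)$ be an open set at every point of which the sequence is neutral. Then $U$ is a topological manifold.
\end{prop}

We first collect the topological tools. A map is \emph{cell-like} if it is proper and onto, and each fiber contracts in each of its neighborhoods. A fiber is \emph{nondegenerate} if it has more than one point.

\begin{thm}\label{tools}
\begin{enumerate}[1)]
\item {\rm(Quinn \cite{Q1,Q2})} A connected ANR homology $4$-manifold with a manifold point is a cell-like image of a $4$-manifold. A connected noncompact $4$-manifold is smoothable. A cell-like map between $4$-manifolds is a limit of homeomorphisms in the majorant topology.
\item {\rm(Gluck \cite{Gl})} A locally tame finite graph in a PL $4$-manifold can be made PL by an arbitrarily small homeomorphism supported near it. Hence a closed $2$-dimensional subpolyhedron can be moved off the graph by such a homeomorphism.
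\item {\rm(Edwards-Kirby \cite{EK})} Let $K$ be a compact subset of an open set $O\subset\R^4$. An embedding $O\to\R^4$ sufficiently close to the inclusion agrees on $K$ with a homeomorphism which is supported in $O$ and is as close to the identity as we wish.
\item {\rm(Edwards \cite[Section 2]{Ed})} Let $\pi:N\to N'$ be a cell-like map from a PL manifold of any dimension. Suppose that its nondegenerate fibers lie in a compact set, have $0$-dimensional image, and miss the $2$-skeleta of a sequence of triangulations with mesh tending to zero. Then $\pi$ is a limit of homeomorphisms.
\end{enumerate}
\end{thm}

\subsection{Cone charts}

Suppose that the relatively closed set $S$ of non-manifold points of $U$ is nonempty. Let $\theta(x,r)$ be the Bishop-Gromov volume ratio, and $\theta(x)=\lim_{r\to0}\theta(x,r)$. The function $\theta$ is a pointwise limit of continuous functions, so $\theta|_S$ is continuous at some $p\in S$. By \cite{CC2}, we have $\theta(p)<1$.

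Replace $U$ by a small open ball about $p$ whose counterpart in $M_i$ is neutral for large $i$. By Proposition \ref{lc} and Fact \ref{lgc}, it is an ANR homology manifold. It has manifold points, so there is a cell-like map $f:N\to U$ from a smooth manifold.

A \emph{$\delta$-chart of scale $r$} consists of a spherical cone $C$ as in Theorem \ref{bps}, with $k\leq2$ and volume density $\theta(p)$, and an open embedding $e:B_{20}(o)\to N$ such that:
\begin{enumerate}[(C1)]
\item $|r^{-1}d(fe(x),fe(x'))-d(x,x')|\leq\delta$ for all $x,x'$,
\item the image of $e$ contains $f^{-1}(B_{19r}(fe(o)))$,
\item $e^{-1}f^{-1}(S)\subset\{|w|\leq\delta\}$.
\end{enumerate}
It is \emph{centered at $a$} if $d(fe(o),a)\leq\delta r$. In a chart, the fibers of $f$ have diameter at most $\delta$. If $k=2$, the density determines $C$: it is $\R^2\times C(\Sph^1)$, where the circle has length $2\pi\theta(p)$.

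\begin{lmm}\label{charts}
For every $\delta>0$ there is $r_0>0$ such that, for all $a\in S\cap B_{r_0}(p)$ and $r\leq r_0$, there is a $\delta$-chart of scale $r$ centered at $a$.
\end{lmm}

\begin{proof}
Let $a_j\in S$, $a_j\to p$ and $r_j\to0$. It suffices to find charts along a subsequence, so assume that $(X,r_j^{-1}d,a_j)\to(C,o)$. For fixed $R,s>0$ and large $j$,
$$\theta(a_j,s)\leq\theta(a_j,Rr_j)\leq\theta(a_j).$$
By the choice of $p$, it follows that $\theta(a_j,Rr_j)\to\theta(p)$. Hence $C$ is a cone of density $\theta(p)<1$, by \cite{CC1}. The same argument shows that every limit of points of $S$ is a vertex of $C$, and so lies on the spine.

Next we show that $C$ is spherical. The cones in Theorem \ref{bps} with density at least $\theta(p)/2$ form a compact set. By that theorem, its spherical and non-spherical parts are at positive distance. By the first paragraph, all the spaces $(X,r^{-1}d,a_j)$ with $r\leq r_j$ are $o(1)$-close to this set. They depend continuously on $r$, and they approach the spherical part as $r\to0$, because $\Gamma_{a_j}=1$. So they are close to the spherical part at $r=r_j$ as well.

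Choose $i_j$ so large that $M_{i_j}\to X$ is an $(r_j/j)$-approximation, and an $(r_j/j)$-equivalence over a fixed neighborhood of $p$. The rescaled $M_{i_j}$ form a neutral cone sequence with limit $C$. By Proposition \ref{lc}, their maps to $C$ are $o(1)$-equivalences over compact sets. The map $f$ is an $\epsilon$-equivalence for every $\epsilon>0$ \cite{Dav}. Composing, we get maps from open subsets of $N$ to $C$ which are $o(1)$-equivalences over compact sets. Theorem \ref{alpha} gives the charts.
\end{proof}

\subsection{General position}

We consider pairs $(K,\mathcal O)$, where $K\subset N$ is closed and $\mathcal O$ is an open cover of $N$. Homeomorphisms of $N$ act on such pairs, while $f$ stays fixed. A fiber of $f$ is \emph{good} if it misses $K$ or lies in a member of $\mathcal O$.

Let $e$ be a chart with $k=2$, and identify its domain with its image. The pair is in \emph{$n$-position} for $e$ if there are disjoint closed disks $Q_1,\dots,Q_n\subset\{|t|<1\}$ such that
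$$K\cap\{|t|\leq5,|w|\leq5\}\subset\bigcup_l\{t\in\operatorname{int}Q_l\},$$
and each set $Q_l\times\{|w|\leq5\}$ lies in a member of $\mathcal O$. The point of the next lemma is that its constant does not depend on $n$. We deal with one disk at each scale.

\begin{lmm}\label{position}
There is $\delta_0\in(0,10^{-6})$, depending only on $\theta(p)$, with the following property. Let $(K,\mathcal O)$ be in $n$-position for a $\delta_0$-chart $e$ of scale $r$. Suppose that $\delta_0$-charts of all scales at most $r$ exist at all points of $S\cap B_r(fe(o))$. Then the pair can be moved by a homeomorphism supported in $\{|t|<2,|w|<2\}$ so that every fiber over $S$ which meets $\{|t|\leq3,|w|\leq3\}$ is good.
\end{lmm}

\begin{proof}
We use induction on $n$. The case $n=0$ is clear. A compactly supported isotopy of the disk $\{|t|<1\}$ gives a homeomorphism supported in $\{|t|<1,|w|<2\}$, which is a product on $\{|w|\leq1\}$. So on $\{|w|\leq1\}$ we may rearrange the disks $Q_l$ freely.

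Suppose that the $t$-projection of $e^{-1}f^{-1}(S)$ omits a point of $\{|t|<1\}$. We move all the disks close to this point. Then $K$ misses the fibers in question, and we are done.

So assume that the projection covers $\{|t|<1\}$. Move $Q_1$ onto the disk of radius $\frac15$ about $(\frac12,0)$, in such a way that its part of $K\cap\{|w|\leq1\}$ projects into the concentric disk of radius $\frac1{10}$. The fibers over $S$ which meet this part of $K$ are now good. Move $Q_2,\dots,Q_n$ into $\{|t|<10^{-3}\}$.

Choose a point of $f^{-1}(S)$ with $t=0$. Let $e'$ be a $\delta_0$-chart of scale $r/100$ centered at its image, with cone $C'$. Put $\psi=100\,e^{-1}e'$, where the factor denotes dilation of $C$. By (C1) and (C2), $\psi$ is an embedding which preserves distances and the vertex up to $O(\delta_0)$, and its image contains $B_{18}(o)$. By our assumption and (C3), the spine of $C$ in $B_{17}(o)$ lies within $O(\delta_0)$ of the image of the spine of $C'$. For small $\delta_0$, the latter spine is therefore $2$-dimensional, and $C'=C$.

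By compactness, $\psi$ is close to an isometry of $(C,o)$. After composing $e'$ with its inverse, we may assume that $\psi$ is close to the identity on $B_{15}(o)$. By Theorem \ref{tools}, if $\delta_0$ is small, $\psi$ agrees on $\bar B_8(o)$ with a homeomorphism which is supported in $B_{12}(o)$ and moves points by less than $\frac1{10}$. Transport this homeomorphism to $N$ by $x\mapsto e(x/100)$, and call the result $\tau$. Then
$$\tau(e(x/100))=e'(x)\qquad\text{for }x\in\bar B_8(o).$$
So after we apply $\tau$, the pair is in $(n-1)$-position for $e'$, with disks $100Q_2,\dots,100Q_n$. Apply the induction hypothesis to $e'$.

The last two moves do not affect $Q_1\times\{|w|\leq1\}$. Consider any other point of $K\cap f^{-1}(S)$ with $|t|\leq4$ in the chart $e$. Either it lies in the support of the last move, or it has $|t|\leq2\cdot10^{-3}$ and $|w|\leq\delta_0$. In both cases it lies in $e'(\{|t|\leq3,|w|\leq3\})$, so its fiber is good.
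\end{proof}

By volume comparison there is a universal $m_0$ with the following property. For $s\leq1$, any $s$-separated subset of $X$ can be colored with $m_0$ colors so that points of the same color are more than $50s$ apart. We fix
$$\lambda=10^{-4},\qquad\delta=\delta_0\lambda^{m_0+1}.$$
Let $r_0$ be given by Lemma \ref{charts}, with $\bar B_{r_0}(p)\subset U$. Put $A=S\cap\bar B_{r_0/2}(p)$.

\begin{lmm}\label{general}
Let $K$ be a closed $2$-dimensional subpolyhedron for some PL structure on $N$, let $\mathcal O$ be an open cover, and let $s>0$ be small. Then there is a homeomorphism $h$, supported in $f^{-1}(B_{r_0}(p))$ and with $d(fh,f)\leq s$, such that every fiber over $A$ is good for $(hK,h\mathcal O)$.
\end{lmm}

\begin{proof}
Take $\delta$-charts of scale $s$ centered at the points of a maximal $s$-separated subset of $A$, and color them as above. Charts of the same color have disjoint images. To the color $c\in\{1,\dots,m_0\}$ we assign the length $\ell=\lambda^c$.

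\smallskip
{\em Part 1. Pushing $K$ into clusters.} We treat the colors in increasing order. In each chart we apply a homeomorphism, supported in $\{|t|<7,|w|<2\ell\}$ and moving points by at most $5\ell$, after which
$$K\cap\{|t|\leq5,|w|\leq\ell\}\subset
\begin{cases}\emptyset,&k\leq1,\\ \{\dist(t,\ell\Z^2)\leq\lambda\ell\},&k=2.\end{cases}$$
If $k\leq1$, we move $K$ off the part $|t|\leq6$ of the spine by Theorem \ref{tools}, and then expand radially in $w$. If $k=2$, we divide the spine into squares of side $\ell$ centered at the points of $\ell\Z^2$. We move $K$ off their edges in $|t|\leq6$, and expand radially in $w$ until $K$ misses the product of these edges with $\{|w|\leq\ell\}$. Then we contract each square towards its center, keeping its boundary fixed. All these moves are cut off near the boundary of the stated support.

The later colors move points by at most $8\lambda\ell$ in a given chart, by (C1). So at the end, in every chart,
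\begin{equation}\label{cluster}
K\cap\{|t|\leq4,|w|\leq\ell/2\}\subset
\begin{cases}\emptyset,&k\leq1,\\ \{\dist(t,\ell\Z^2)\leq9\lambda\ell\},&k=2.\end{cases}
\end{equation}

{\em Part 2. Separating the clusters.} Every $z\in K\cap f^{-1}(A)$ lies in the part $|t|\leq2$ of some chart. By \eqref{cluster} and (C3), this chart has $k=2$, and $z$ is within $10\lambda\ell$ of a lattice point $q$ of the spine. Assign to $z$ the ball $e(B_{\ell/5}(q))$.

There are finitely many such balls. Select a maximal disjoint family, taking balls with larger $\ell$ first. The ball assigned to any $z$ meets a selected ball $e(B_{\ell/5}(q))$ with at least as large a value of $\ell$. Then $z$ is within $0.45\ell$ of $q$ in the chart $e$. By \eqref{cluster}, it is within $10\lambda\ell$ of $q$.

After a translation and a dilation, each selected ball is a $\delta_0$-chart of scale $\ell s/100$. These new charts have disjoint images. In each of them $K\subset\{|t|<\frac1{10}\}$, and their unit balls cover $K\cap f^{-1}(A)$.

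\smallskip
{\em Part 3. Applying Lemma \ref{position}.} In each new chart, cover the part $|t|\leq\frac15$ of the spine by the squares of a fine grid, so that each square lies in a member of $\mathcal O$. Move $K$ off the edges by a homeomorphism small enough to preserve this property. Let $Q_l$ be slightly smaller concentric squares. For some $\eta>0$, the set $K\cap\{|t|\leq5,|w|\leq\eta\}$ projects into their interiors, and each $Q_l\times\{|w|\leq\eta\}$ lies in a member of $\mathcal O$.

A radial expansion in $w$, supported in $\{|t|<2,|w|<6\}$, now puts the pair in $n$-position for some $n$. We apply Lemma \ref{position}. Afterwards, $K\cap f^{-1}(A)$ is still contained in the parts $|t|<2$ of the new charts. Hence all fibers over $A$ are good. The total displacement, measured in $X$, is less than $s$.
\end{proof}

\vspace{0.2cm}
\noindent\textbf{Proof of Proposition \ref{manifold}:}
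Let $\mathcal F$ be the uniform closure of the set of maps $fh$, where $h$ is a homeomorphism supported in $f^{-1}(\bar B_{r_0}(p))$. It is a complete metric space, and its elements are cell-like maps $N\to U$ \cite[Section 17]{Dav}. Let $K_1,K_2,\dots$ be the $2$-skeleta of triangulations of $N$ with mesh tending to zero.

Fix $j$ and $\epsilon>0$. Consider the maps $g\in\mathcal F$ for which every fiber over $A$ meeting $K_j$ has diameter less than $\epsilon$. They form an open set. This set is dense: to approximate $fh_0$, apply Lemma \ref{general} to the image under $h_0$ of $K_j$ and of a fine cover. So there is a dense $G_\delta$ set $\mathcal F_0$ of maps whose nondegenerate fibers over $A$ miss every $K_j$.

For closed $T\subset A$, let $\mathcal F_T$ be the $G_\delta$ set of maps which are one-to-one over $T$. We show that it is dense by induction on $\dim T$, starting with $T=\emptyset$. Choose a countable basis of $T$ whose members have frontiers $T_l$ of smaller dimension. By Baire's theorem, $\mathcal F_0\cap\bigcap_l\mathcal F_{T_l}$ is dense. Take $g$ in this set, and write $g=g'\pi$, where $\pi:N\to N'$ collapses exactly the fibers over $T$.

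The nondegenerate fibers of $\pi$ lie over $T\setminus\bigcup_lT_l$, which has dimension at most zero. By part 4) of Theorem \ref{tools}, $N'$ is a manifold. By part 1), $\pi$ is a limit of homeomorphisms $\psi_m$ which agree with $\pi$ outside a small neighborhood of $g^{-1}(T)$. The maps $g'\psi_m$ are one-to-one over $T$ and converge to $g$. They belong to $\mathcal F$, since $g'\psi_m=\lim_lg\psi_l^{-1}\psi_m$. This completes the induction.

Now take $g\in\mathcal F_A$. The set $B_{r_0/2}(p)\setminus A$ is a manifold. Over it, we replace $g$ by a homeomorphism whose distance from $g$ tends to zero at the frontier. The result is a proper continuous bijection from an open subset of $N$ onto $B_{r_0/2}(p)$. So $p$ is a manifold point, which contradicts $p\in S$.
\qed

\section{The limit space is an orbifold}\label{secproof}

\noindent\textbf{Proof of Theorem \ref{main}:}
Statement 2) is Proposition \ref{finite}.

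If the sequence is not neutral at some point $x$, pass to a subsequence along which $B_{r_i}(x)\cap M_i$ is non-neutral for some $r_i\to0$. Then repeat with another point, if there is one. By \eqref{pigeon}, this process stops after at most $b$ steps. Let $F$ consist of the chosen points and $\Sigma(X)$. By Proposition \ref{manifold}, $X\setminus F$ is a manifold. Statement 3) follows from Proposition \ref{lc}, Fact \ref{lgc} and Theorem \ref{alpha}.

It remains to prove 1) at $x\in F$. Put $Z=\Sph^3/\Gamma_x$. We claim that for all small $r$ there is an open embedding $\phi_r:Z\times(\frac18,8)\to X$ such that
$$|r^{-1}d(x,\phi_r(z,t))-t|<0.01,$$
and whose image contains $B_{4r}(x)\setminus B_{r/4}(x)$.

Suppose that this fails along $r_j\to0$. We may assume that the rescalings converge to a tangent cone, and that the closed annuli of radii $r_j/10$ and $10r_j$ are disjoint and miss $F$. By \eqref{pigeon}, all but at most $b$ of the open annuli are neutral in $M_i$ for infinitely many $i$. For each such $j$, choose such an index $i_j$ so large that $M_{i_j}\to X$ is an $(r_j/j)$-approximation and an $(r_j/j)$-equivalence over the annulus. By Proposition \ref{lc}, the rescaled sequence $M_{i_j}$ is $LC^\infty$ on the annulus of radii $\frac1{10}$ and $10$ in the cone. Hence the rescaled annuli of $X$ also map to it by $o(1)$-equivalences over compact subsets. They are manifolds, so Theorem \ref{alpha} gives $\phi_{r_j}$, a contradiction.

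For $j\geq j_0$, let $Z^j=\phi_{2^{-j}}(Z\times\{1\})$, and let $V_j$ be the compact region between $Z^j$ and $Z^{j+1}$. It lies in a collar of $Z^j$, and also in a collar of $Z^{j+1}$. So it is an invertible topological cobordism. We now use Stallings' infinite process \cite{St}. Put $P_j=V_{j_0}V_{j_0+1}\cdots V_j$, so that $V_{j+1}\cong P_j^{-1}P_{j+1}$. Then
$$\bigcup_{j\geq j_0}V_j\cong(P_{j_0}P_{j_0}^{-1})(P_{j_0+1}P_{j_0+1}^{-1})\cdots\cong Z\times[0,\infty).$$
The one-point compactification of the left side is a closed neighborhood of $x$. So this neighborhood is a closed cone over $\Sph^3/\Gamma_x$.
\qed

\vspace{0.2cm}
\noindent\textbf{Proof of Proposition \ref{tori}:}
By \cite{An2}, loops in $M_i$ shorter than a uniform constant have finite order, so they are null-homotopic. Hence balls of a uniform radius lift to the universal cover, and embed topologically in $\Sph^4$. In particular the sequence is neutral at every point, and we may take $F=\Sigma(X)$ without passing to a subsequence.

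Let $x\in\Sigma(X)$. Suitable rescalings form a neutral cone sequence converging to a tangent cone at $x$. By \eqref{neck}, the space form $\Sph^3/\Gamma_x$ embeds locally flatly in $\Sph^4$. By Crisp-Hillman \cite[Theorem 2.2]{CH}, used in the same way in \cite{Zh}, the only such nontrivial groups are $Q_8$ and $I^*$. Proposition \ref{poincare} excludes $I^*$.

If $\Sigma(X)$ is empty, then 3) of Theorem \ref{main} embeds the closed manifold $X$ in $M_i$. This embedding is a homeomorphism.
\qed

\end{document}
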